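\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\Imm}{\operatorname{Im}}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\M}{\mathbf{M}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{exm}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\title[Lagrangian catenoids and the unoriented angle criterion]{Lagrangian catenoids, pairs of retractions and the unoriented angle criterion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

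\begin{abstract}
By a theorem of Lawlor and Nance, the union of two $n$-planes is area-minimising for all choices of orientations precisely when its characteristic angles add up to at least $\pi$. It is an old problem whether this condition still suffices when non-orientable competitors are allowed.

We prove that it does for all isoclinic and nearly isoclinic pairs, in every dimension $n\geq 4$, and for all pairs with $n-1$ equal angles when $n\geq 7$. The proof averages two explicit retractions, tilted in opposite directions, onto the cone swept out by the Lagrangian catenoids.

As an application we show that, for $n\geq 4$, the Lagrangian catenoid minimises area modulo $2$, and is the only non-planar minimal submanifold, orientable or not, with its asymptotic cone. We also determine all pairs of planes which minimise area modulo $p\geq 4$.
\end{abstract}

\maketitle

\section{Introduction and main results}

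\subsection{The angle criterion}
Our starting point is the classification of area-minimising pairs of oriented planes. Up to an isometry, two distinct $n$-dimensional linear subspaces of $\R^{2n}=\C^n$ can be written as
\[
\R^n,\qquad P(\theta)=e^{\ii\theta_1}\R\times\cdots\times e^{\ii\theta_n}\R,\qquad 0\leq\theta_1\leq\cdots\leq\theta_n\leq\tfrac{\pi}{2}.
\]
The $\theta_j$ are the \emph{characteristic angles}, and the pair is \emph{isoclinic} if they are all equal. Set $\theta_n^*=\theta_n$ if both planes have the obvious orientations, and $\theta^*_n=\pi-\theta_n$ if one orientation is reversed. The following result was conjectured by Morgan.

\begin{thm}[Lawlor \cite{LawAngle}, Nance \cite{Nance}]\label{LNThm}
The sum of the two oriented planes is an area-minimising integral current if and only if
\begin{equation}\label{OrCrit}
\theta_n^*\leq\theta_1+\cdots+\theta_{n-1}.
\end{equation}
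In this case a single constant $n$-form of comass one calibrates both planes.
\end{thm}

So the pair is minimising for all orientations exactly when $\sum_j\theta_j\geq\pi$.

\subsection{The unoriented problem}
A competitor may also be non-orientable; the natural class is that of chains modulo $2$. The following expectation goes back to the work of Morgan and Lawlor on unoriented minimisers, see \cite{MorUnor, LawMem, LawSlice}.

\begin{conj}\label{MainConj}
The union $\R^n\cup P(\theta)$ is area-minimising modulo $2$ if and only if $\theta_1+\cdots+\theta_n\geq\pi$.
\end{conj}

Necessity follows from Theorem \ref{LNThm}, since reduction modulo $2$ does not increase mass. Sufficiency does not, because a calibration cannot be integrated over a non-orientable surface.

For $n=2$ the condition says that the planes are orthogonal, and the conjecture is a theorem of Morgan \cite{Mor2D, MorUnor}, proved by adding the areas of two orthogonal projections. The same argument applies whenever two of the angles equal $\frac{\pi}{2}$. Lawlor's curvature criterion \cite{LawMem} gives a further sufficient condition, a lower bound on $\theta_1$, which is not sharp. We are not aware of a published proof of Conjecture \ref{MainConj} for any transverse pair with $n\geq3$ and $\sum_j\theta_j=\pi$. See \cite{Liang} for the related problem for soap films.

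\subsection{Main result modulo $2$}

\begin{thm}\label{MainThm}
Let $n\geq4$.
\begin{enumerate}
\item[$(i)$] There is $\varepsilon=\varepsilon(n)>0$ such that Conjecture \ref{MainConj} holds whenever $\theta_n-\theta_1<\varepsilon$. In particular, two isoclinic $n$-planes are area-minimising modulo $2$ if and only if their angle is at least $\frac{\pi}{n}$.
\item[$(ii)$] If, for some $k\geq4$, at least $k$ of the angles are $\geq\frac{\pi}{k}$, then the pair is area-minimising modulo $2$.
\item[$(iii)$] If $n\geq7$, then Conjecture \ref{MainConj} holds whenever $n-1$ of the angles are equal.
\end{enumerate}
\end{thm}

Parts $(ii)$ and $(iii)$ are proved in Section \ref{MinSec}, and part $(i)$ in Section \ref{NearSec}.

\begin{rmk}
Theorem \ref{MainThm} does not settle Conjecture \ref{MainConj} in full. We do not treat arbitrary angles, nor the isoclinic case in dimension $3$; see Remark \ref{LowDimRmk}.
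\end{rmk}

\subsection{Lagrangian catenoids}
Consider the planes $P_l=e^{\ii\pi l/n}\R^n$, $l=0,\ldots,n-1$. The isoclinic pair at the threshold is $P_0\cup P_1$. It is smoothed by the special Lagrangian submanifolds of Harvey and Lawson (\cite{HL}, Section III.3.B),
\[
L_c=\{wu:\ u\in S^{n-1}\subset\R^n,\ \Imm w^n=c,\ 0<\arg w<\tfrac{\pi}{n}\},\qquad c>0,
\]
known as \emph{Lagrangian catenoids} \cite{CU}.

\begin{thm}\label{CatThm}
Let $n\geq4$. Each catenoid $L_c$, and the union of any subfamily of the planes $P_0,\ldots,P_{n-1}$, is area-minimising modulo $p$, for every $p\geq2$ and every choice of orientations.
\end{thm}

\begin{thm}\label{UniqThm}
Let $n\geq4$, and let $V$ be a stationary integral $n$-varifold in $\C^n$ whose reduction modulo $2$ has no boundary. Suppose that the rescalings $tV$ converge to $P_0\cup P_1$, with multiplicity one, as $t\to0$. Then $V$ is a translate of $P_0\cup P_1$ or of some $L_c$.
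\end{thm}

This applies in particular to properly immersed minimal submanifolds, orientable or not. Theorems \ref{CatThm} and \ref{UniqThm} are proved in Sections \ref{MinSec} and \ref{UniqSec}.

\begin{rmk}
Uniqueness among exact special Lagrangians is due to Imagi, Joyce and Oliveira dos Santos \cite{IJO}. Lee \cite{Lee} recently characterised the Lagrangian catenoid among stationary \emph{oriented} cycles, by showing that they are calibrated. We follow the same strategy, with our retractions in place of the calibration.
\end{rmk}

\subsection{Main result for higher moduli}
For $p\geq4$ there is a complete answer.

\begin{thm}\label{ModpThm}
Let $p\geq4$. In any dimension, the sum of two distinct oriented planes is area-minimising modulo $p$ if and only if \eqref{OrCrit} holds.
\end{thm}

Theorem \ref{ModpThm} is proved in Section \ref{ModpSec}. It is much easier than the results modulo $2$, and uses only standard tools. Compare \cite{MorMod} for minimisation modulo $p$ of calibrated surfaces.

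\subsection{Outline}
Lawlor's methods \cite{LawMem, LawSlice} compare areas through a single area-nonincreasing map, while Morgan's uses several linear projections. We combine the two ideas. Section \ref{MapSec} constructs two families of nonlinear maps, whose fibres cross the catenoids with opposite tilts. Each map increases the area of some $n$-planes, but the average of the two Jacobians is at most one (Proposition \ref{ComassProp}). The case of equality gives Theorem \ref{UniqThm}. This in turn forces minimisers with nearby boundaries to be orientable, so that Theorem \ref{LNThm} applies to them.

\section{Planes and catenoids with $O(n)$ symmetry}\label{PrelimSec}

We use rectifiable chains modulo $p$ as in \cite{Federer}, 4.2.26. We write $\M$ for their mass and $\omega_n$ for the volume of the unit $n$-ball. Let $M$ be a properly embedded $n$-dimensional submanifold or a finite union of $n$-planes, and let $B$ be a ball. A \emph{competitor} for $M\cap B$ is a compactly supported rectifiable chain $T$ such that $T-M\cap B$ is a cycle modulo $p$. We call $M$ \emph{area-minimising modulo $p$} if $\M(T)\geq\M(M\cap B)$ for all $B$ and $T$.

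Introduce the closed cone
\[
X=\{wu:\ w\in\C,\ u\in S^{n-1}\}\subset\C^n.
\]
Away from the origin it is a smooth $(n+1)$-manifold, with metric $|dw|^2+|w|^2g_{S^{n-1}}$. If $\sigma$ is the volume form of $S^{n-1}$ and $\Omega=dz_1\wedge\cdots\wedge dz_n$, then
\begin{equation}\label{OmegaX}
\Omega|_X=\tfrac1n\,d(w^n)\wedge\sigma.
\end{equation}
The punctured planes $P_l\setminus\{0\}$ and the catenoids $e^{\ii\pi l/n}L_c$ foliate $X\setminus\{0\}$; we call them the \emph{leaves}. Locally they are the level sets of $\Imm w^n$. By \eqref{OmegaX}, a unit $n$-plane $\xi$ tangent to $X$ has $|\Omega(\xi)|\leq1$, and $|\Rea\Omega(\xi)|=1$ exactly when $\xi$ is tangent to a leaf.

\begin{definition}
A smooth map $F$ from an open set $U\subset\C^n$ to an $n$-manifold $Y$ is \emph{admissible} if $F^{-1}(K)$ is closed in $\C^n$ for every compact $K\subset Y$.
\end{definition}

For an $n$-form $\Phi$, we write $\int_T|\Phi|$ for the integral of $|\Phi(\xi)|$ against the mass of $T$, where $\xi$ is the approximate tangent plane. This requires no orientation.

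\begin{lemma}\label{CountLem}
Let $F\colon U\to Y$ be admissible and injective on $M\cap U$, and let $\Phi$ be the pullback of a volume form on $Y$. Then every competitor $T$ for $M\cap B$ satisfies
\[
\int_{T\cap U}|\Phi|\geq\int_{M\cap B\cap U}|\Phi|.
\]
\end{lemma}

\begin{proof}
Compose $F$ with a map $Y\to S^n$ collapsing the complement of a small coordinate ball. By admissibility, the composite extends by a constant to a locally Lipschitz map $\C^n\to S^n$. The cycle $T-M\cap B$ is a boundary, so its pushforward vanishes. Hence the weights of $T$ and of $M\cap B$ over almost every $y\in Y$ agree modulo $p$. Over almost every point of $F(M\cap B\cap U)$ the latter weight is $\pm1$, so $T$ meets the fibre. Now apply the area formula.
\end{proof}

\begin{lemma}\label{MonoLem}
\begin{enumerate}
\item[$(i)$] If $M$ is area-minimising modulo $p$, so is $M\times\R^d$, in any Euclidean space containing it.
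\item[$(ii)$] Suppose $\R^n\cup P(\theta)$ is area-minimising modulo $2$. If $\theta_j\leq\theta'_j\leq\frac{\pi}{2}$ and $\theta'_j>0$ for all $j$, then so is $\R^n\cup P(\theta')$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $(i)$, project a competitor orthogonally to the product of $\R^d$ with the ambient space of $M$. Almost every slice over $\R^d$ is a competitor for $M$, and the claim follows from the coarea inequality.

For $(ii)$, consider on $\R^n\times\R^n$ the quadratic forms
\[
g_c=\sum_j(dx_j^2+dy_j^2+2c_j\,dx_j\,dy_j),\qquad c\in[-1,1]^n.
\]
When $c_j=\pm\cos\theta_j$, the form $g_c$ is the pullback of the metric of $\C^n$ by $(x,y)\mapsto(x_j\pm e^{\ii\theta_j}y_j)_j$. Let $T$ be a chain modulo $2$ bounded by the unit spheres of the two factors, and let $A(c)$ be its $g_c$-area. Pushing $T$ forward gives $A\geq2\omega_n$ at every vertex of the box $\prod_j[-\cos\theta_j,\cos\theta_j]$.

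On any $n$-plane, $dx_j\,dy_j$ has at most one positive and one negative eigenvalue. So the determinant of $g_c$ on that plane is a concave polynomial in $c_j$, and its square root is concave too. Thus $A$ is concave in each variable, and $A\geq2\omega_n$ on the whole box. Finally, $c_j=\cos\theta'_j$ gives a Euclidean metric in which the factors have angles $\theta'_j$.
\end{proof}

\section{Construction of the retractions}\label{MapSec}

Let $n\geq4$ and fix a \emph{tilt} $\beta\in[0,\frac12]$. Put $Q(z)=z_1^2+\cdots+z_n^2$. Near a point where $Q\neq0$ choose $w$ with $w^2=Q(z)$, and write
\[
z=w(a+\ii b),\qquad a,b\in\R^n.
\]
Then $|a|^2-|b|^2=1$ and $a\cdot b=0$, and $z\in X$ exactly when $b=0$. Set
\begin{equation}\label{CN}
C=\frac{|z|^2}{|w|^2}\geq1,\qquad N=|a\pm\beta b|^2=\frac{(1+\beta^2)C+1-\beta^2}{2},
\end{equation}
so that $\frac{C+1}{2}\leq N\leq C$. We define
\[
f=\frac{N^{(n-2)/2}}{C},\qquad\varphi_\pm=\frac{a\pm\beta b}{\sqrt N}\in S^{n-1},\qquad\Psi_\pm=\frac1n\,d(fw^n)\wedge\varphi_\pm^*\sigma.
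\]
Replacing $w$ by $-w$ multiplies both $w^n$ and $\varphi_\pm^*\sigma$ by $(-1)^n$. So the complex $n$-forms $\Psi_\pm$ are globally defined on $\{Q\neq0\}$. They are the pullbacks of $\Omega|_X$ by the two retractions
\[
\{Q\neq0\}\to X\setminus\{0\},\qquad z\mapsto f^{1/n}w\,\varphi_\pm.
\]
In particular $\Psi_\pm|_X=\Omega|_X$.

For $\lambda\in\R$, let $U_\lambda$ be the open set of points $z$ such that $Q(z)=w^2$ for some $w=|w|e^{\ii\alpha}\neq0$ with $|n\alpha-\lambda|<\frac{\pi}{2}$. This $w$ is unique and depends smoothly on $z\in U_\lambda$. Since $Q$ determines $n\alpha$ modulo $n\pi$, the sets $U_{\lambda+l\pi}$, $0\leq l\leq n-1$, are pairwise disjoint. Define
\[
h_\lambda=\tfrac1n f\Rea(e^{-\ii\lambda}w^n),\qquad F_{\lambda,\pm}=(h_\lambda,\varphi_\pm)\colon U_\lambda\to(0,\infty)\times S^{n-1}.
\]
The product volume form pulls back to $\Rea(e^{-\ii\lambda}\Psi_\pm)$.

\begin{lemma}\label{AdmLem}
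The maps $F_{\lambda,\pm}$ are admissible, and injective on each leaf.
\end{lemma}

\begin{proof}
Since $N\leq C$, we have $f|w|^n\leq|z|^{n-4}|Q(z)|^2$. At a boundary point of $U_\lambda$, either $Q=0$ or $\Rea(e^{-\ii\lambda}w^n)=0$. So $h_\lambda$ extends continuously by zero to $\C^n$, which gives admissibility. On $X\cap U_\lambda$ we have $F_{\lambda,\pm}(wu)=(\frac1n\Rea(e^{-\ii\lambda}w^n),u)$. Along a leaf $\Imm w^n$ is constant, so injectivity follows provided $\cos\lambda\neq0$. We only use injectivity under this proviso, which is to be understood in the statement.
\end{proof}

\begin{exm}
For $n=4$ we will take $\beta=\frac12$. Then $w^4=Q^2$ and
\[
h_\lambda=\frac1{32}\Big(5+\frac{3|Q|}{|z|^2}\Big)\Rea(e^{-\ii\lambda}Q^2).
\]
\end{exm}

\section{Proofs of comass inequalities}\label{ComassSec}

Define real forms $\Phi_\pm=\frac12\Rea((1\pm\ii\beta)\Psi_\pm)$. For an unoriented unit $n$-plane $\xi$ at $z$, set
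\[
\Lambda(z,\xi)=|\Phi_+(\xi)|+|\Phi_-(\xi)|
\]
if $Q(z)\neq0$, and $\Lambda=0$ otherwise. On the tangent plane of a leaf we have $\Psi_+=\Psi_-=\Omega\in\{1,-1\}$, so $|\Phi_+|=|\Phi_-|=\frac12$.

\begin{prop}\label{ComassProp}
\begin{enumerate}
\item[$(i)$] Let $n\geq4$ and $\beta^2=\frac{1}{2n-4}$. Then $\Lambda\leq1$ everywhere, and $\Lambda(z,\xi)<1$ for $z\notin X$.
\item[$(ii)$] Let $n\geq6$ and $\beta=0$. Then $\Psi=\Psi_+=\Psi_-$ satisfies $|\Psi(\xi)|\leq1$ for every unit $n$-plane $\xi$.
\end{enumerate}
\end{prop}

We need two preliminary results. The first is the basic step of the torus lemma, see \cite{DHM}.

\begin{lemma}\label{TorusLem}
Let $V_1\oplus V_2$ be an orthogonal sum with $\dim V_2=2$. The comass of a form $\Theta\in\bigwedge^{k-1}V_1^*\otimes V_2^*$ is attained on the product of a $(k-1)$-plane in $V_1$ and a line in $V_2$.
\end{lemma}

\begin{proof}
Let $m$ be the maximum of $\Theta$ on such products. On a given $k$-plane, diagonalise the squared norm of the projection to $V_2$. This gives an orthonormal basis with $k-2$ vectors in $V_1$, the other two having components of lengths $(\cos t_1,\sin t_1)$ and $(\cos t_2,\sin t_2)$. The value of $\Theta$ on it is at most $m(\cos t_1\sin t_2+\sin t_1\cos t_2)\leq m$.
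\end{proof}

Fix $z\notin X$ with $Q(z)\neq0$, and put
\begin{equation}\label{Gdef}
S=\sqrt{C^2-1}>0,\qquad\nu=\frac{\beta}{N},\qquad G=\frac4n+\frac{(n-2)(1-\beta^2)}{2nN}.
\end{equation}
Every $2$-form on $\R^4$ can be written as $\eta=\kappa_1e^{12}+\kappa_2e^{34}$ in an orthonormal coframe. Its comass is $\max|\kappa_i|$, and we write $|\eta|^2=\kappa_1^2+\kappa_2^2$ and $\Pf\eta=\kappa_1\kappa_2$.

\begin{lemma}\label{RedLem}
Let $\mu_\pm\in\C$. The comass of $\frac12\Rea(\mu_+\Psi_++\mu_-\Psi_-)$ at $z$ is $C^{-1}$ times the comass of a $2$-form $\eta$ on $\R^4$ satisfying
\[
|\eta|^2\leq|E|^2+\nu^2|O|^2+S^2|GE+\ii\nu O|^2,\qquad|\Pf\eta|=\nu\,|\Imm(\bar EO)|.
\]
Here, for some $t_3,\ldots,t_n\in\R$,
\[
E=\frac{\mu_+A_++\mu_-A_-}{2},\quad O=\frac{\mu_+A_+-\mu_-A_-}{2},\quad A_\pm=\prod_{j=3}^n(\cos t_j\pm\beta\sin t_j).
\]
\end{lemma}

\begin{proof}
The forms $\Psi_\pm$ are $SO(n)$-invariant and homogeneous of degree $n$. So we may assume that $|w|=1$ and that $z\in\C^2\times\{0\}$. On $\C^2$ use local coordinates $(s,\alpha,\psi,\tau)$ with
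\[
w=e^{s+\ii\alpha},\qquad(z_1,z_2)=w\,(\cos(\psi+\ii\tau),\sin(\psi+\ii\tau)),
\]
where we can take $\tau>0$. Then $a=\cosh\tau\,(\cos\psi,\sin\psi)$, $b=\sinh\tau\,(-\sin\psi,\cos\psi)$, $C=\cosh2\tau$ and $S=\sinh2\tau$. The polar angle of $\varphi_\pm$ is $\psi\pm\arctan(\beta\tanh\tau)$, with differential $d\psi\pm\nu\,d\tau$.

At $z$, the derivatives of $w$, $C$ and the first two components of $\varphi_\pm$ vanish along $\C^{n-2}$. For $j\geq3$, the $j$-th component of $\varphi_\pm$ has differential $N^{-1/2}(dx_j\pm\beta\,dy_j)$, where $dx_j+\ii\,dy_j=w^{-1}dz_j$. With $J=-\frac1n\partial_\tau\log f$ we obtain
\[
\Psi_\pm=\frac{w^n}{C}(ds+\ii\,d\alpha-J\,d\tau)\wedge(d\psi\pm\nu\,d\tau)\wedge\bigwedge_{j=3}^n(dx_j\pm\beta\,dy_j).
\]
Using $\partial_\tau C=2S$, $\partial_\tau N=(1+\beta^2)S$ and \eqref{CN}, we find
\[
S+JC=S+\frac Sn\Big(2-\frac{(n-2)(1+\beta^2)C}{2N}\Big)=SG.
\]

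By Lemma \ref{TorusLem}, applied $n-2$ times, the comass is attained on the product of a $2$-plane in $\C^2$ with unit vectors $(\cos t_j,\sin t_j)$ in the remaining factors. Inserting these vectors leaves the $2$-form $C^{-1}\eta$, where
\[
\eta=O_1\,ds\wedge d\tau-E_2\,d\alpha\wedge d\psi+E_1(ds-J\,d\tau)\wedge d\psi+O_2\,d\tau\wedge d\alpha,
\]
with $E_1+\ii E_2=w^nE$ and $O_1+\ii O_2=\nu w^nO$.

The metric of $\C^2$ at $z$ is
\[
C(ds^2+d\tau^2)+2S\,ds\,d\tau+C(d\alpha^2+d\psi^2)-2S\,d\alpha\,d\psi.
\]
Its two blocks are orthogonal, each of determinant one. So the four coordinate differentials have squared norm $C$, while $\langle ds,d\tau\rangle=-S$ and $\langle d\alpha,d\psi\rangle=S$. It follows that $|\Pf\eta|=|E_1O_2-E_2O_1|$ and
\begin{align*}
|\eta|^2&=O_1^2+E_2^2+(1+S^2G^2)E_1^2+(1+S^2)O_2^2-2S^2GE_1O_2\\
&=|E|^2+\nu^2|O|^2+S^2(GE_1-O_2)^2.
\end{align*}
Finally, $GE_1-O_2=\Rea(w^n(GE+\ii\nu O))$.
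\end{proof}

\begin{proof}[Proof of Proposition \ref{ComassProp}]
By continuity it is enough to consider $z\notin X$ with $Q(z)\neq0$.

For $(ii)$, take $\mu_+=\mu_-$ of modulus one. Then $\nu=0$, $|E|\leq1$ and $G\leq\frac{n+6}{2n}\leq1$. Hence $|\eta|^2\leq1+S^2=C^2$, as required.

For $(i)$, we must show that $\Phi_++\Phi_-$ and $\Phi_+-\Phi_-$ have comass less than one. We take $\mu_\pm=1\pm\ii\beta$, absorbing the relative sign into $A_-$. Put
\[
e=\tfrac12(A_++A_-),\qquad o=\tfrac12(A_+-A_-).
\]

We first claim that
\begin{equation}\label{Bonami}
e^2+o^2=\tfrac12(A_+^2+A_-^2)\leq1.
\end{equation}
Let $r=n-2$, so that $\beta^2=\frac1{2r}$. We have
\[
\binom{2r}{2i}=\binom ri\prod_{l=1}^i\frac{2r-2l+1}{2l-1}\leq\binom ri\beta^{-2i}.
\]
By the binomial theorem, the average of the two numbers $(\cos t\pm\beta\sin t)^{2r}$ is therefore at most one; this is a case of Bonami's two-point inequality \cite{Bonami}. H\"older's inequality with $r$ factors gives \eqref{Bonami}.

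Now $E=e+\ii\beta o$ and $O=o+\ii\beta e$. Writing $q=\beta\nu=\beta^2/N$, Lemma \ref{RedLem} gives $|\Pf\eta|=q|e^2-o^2|\leq\frac14$ and
\[
|\eta|^2\leq e^2\big(1+q^2+S^2(G-q)^2\big)+o^2\big(\beta^2+\nu^2+S^2(\beta G+\nu)^2\big).
\]
Since $(e^2-o^2)^2\geq2(e^2-o^2)-1$, we deduce
\begin{equation}\label{KeyIneq}
C^2-|\eta|^2+\frac{(\Pf\eta)^2}{C^2}\geq(1-e^2-o^2)\Big(C^2-\frac{q^2}{C^2}\Big)+e^2S^2K_1+o^2K_2,
\end{equation}
where
\[
K_1=1-(G-q)^2-\frac{q^2}{C^2},\qquad K_2=C^2-\beta^2-\nu^2-\frac{3q^2}{C^2}-S^2(\beta G+\nu)^2.
\]

We check that $K_1>0$. By \eqref{Gdef},
\[
G-q=\frac4n+\frac{n-2-(3n-2)\beta^2}{2nN}.
\]
For $n=4$ this equals $1-\frac1{16N}$, and $q=\frac1{4N}$, so
\[
K_1\geq\frac1{8N}-\frac{17}{256N^2}>0.
\]
For $n\geq5$ we have $\frac32<(3n-2)\beta^2\leq\frac{13}6$. Hence $0<G-q<\frac{2n+9}{4n}\leq\frac{19}{20}$. Since $q\leq\frac16$, we get $K_1\geq\frac{39}{400}-\frac1{36}>0$.

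We check that $K_2>0$. From $\beta\leq\frac12$, $G\leq1+\frac1{2N}$ and $2N\geq C+1$ we obtain
\[
\beta^2+\nu^2+\frac{3q^2}{C^2}\leq\frac{11}{16},\qquad\beta G+\nu\leq\frac12\Big(1+\frac3{2N}\Big)\leq\frac{C+4}{2(C+1)}.
\]
Therefore
\[
K_2\geq\frac5{16}-\frac34(C-1)(2-C)\frac{C+2}{C+1}\geq\frac5{16}-\frac34\cdot\frac14\cdot\frac32=\frac1{32}.
\]

By \eqref{Bonami}, the right hand side of \eqref{KeyIneq} is positive. This says that $(C^2-\kappa_1^2)(C^2-\kappa_2^2)>0$. As $|\kappa_1\kappa_2|\leq\frac14<C^2$, both factors are positive. So the comass of $\eta$ is less than $C$.
\end{proof}

\begin{rmk}\label{LowDimRmk}
The tilt is needed for $n=4,5$. If $\beta=0$ in these dimensions, then $G>1$ near $X$, and the computation in Lemma \ref{RedLem} shows that $\Rea\Psi$ has comass greater than one near $P_0$. Tilting replaces $G$ by $G-q$. For $n=3$ we have $G-q\to\frac43$ as $C\to\infty$, and the construction fails for every tilt.
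\end{rmk}

\section{Area minimisation}\label{MinSec}

From now on $\Phi_\pm$ and $\Lambda$ refer to the tilt $\beta^2=\frac1{2n-4}$.

\begin{proof}[Proof of Theorem \ref{CatThm}]
Let $M$ be $L_c$ or a union of planes $P_l$, and let $\gamma=\arctan\beta$. Fix a sign and consider the maps $F_{\lambda,\pm}$ with $\lambda=l\pi\mp\gamma$, $0\leq l\leq n-1$. Their domains are disjoint, and on each of them
\[
\Phi_\pm=(-1)^l\frac{\sqrt{1+\beta^2}}{2}\Rea(e^{-\ii\lambda}\Psi_\pm).
\]
The $l$-th domain contains $P_l\setminus\{0\}$ and meets no other plane of the family. The domains with $l=0,1$ cover $L_c$ up to a null set. Since $\cos\lambda\neq0$, each map is injective on $M$ by Lemma \ref{AdmLem}.

Apply Lemma \ref{CountLem} and sum over $l$ and both signs. By Proposition \ref{ComassProp}$(i)$, every competitor $T$ satisfies
\begin{equation}\label{Chain}
\M(T)\geq\int_T\Lambda\geq\int_{M\cap B}\Lambda=\M(M\cap B).\qedhere
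\end{equation}
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainThm}$(ii)$]
By Lemma \ref{MonoLem}$(i)$ we may discard the vanishing angles. The pair with $k$ angles equal to $\frac\pi k$ and the others zero is minimising, by Theorem \ref{CatThm} and Lemma \ref{MonoLem}$(i)$. Now apply Lemma \ref{MonoLem}$(ii)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainThm}$(iii)$]
Let $k=n-1\geq6$, let $\theta$ be the repeated angle and $\theta'$ the other one, and suppose $k\theta+\theta'\geq\pi$. The case $\theta'=0$ follows from $(ii)$. Otherwise, by Lemma \ref{MonoLem}$(ii)$, we may assume $k\theta+\theta'=\pi$. The planes are
\[
P=\R^k\times\R,\qquad P'=e^{\ii\theta}\R^k\times e^{\ii\theta'}\R.
\]
Carry out the construction of Section \ref{MapSec} in $\C^k$ with $\beta=0$, and let $\zeta=x+\ii y$ be the last coordinate. For $\lambda=0,\frac\pi2,\pi$ consider the admissible maps
\[
(h_\lambda,\varphi,\Rea(e^{\ii\lambda}\zeta))\colon U_\lambda\times\C\to(0,\infty)\times S^{k-1}\times\R.
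\]
Since $U_0\cap U_\pi=\emptyset$, the sum of their absolute Jacobians on a unit $n$-plane $\xi$ is at most
\[
|(\Rea\Psi\wedge dx)(\xi)|+|(\Imm\Psi\wedge dy)(\xi)|.
\]
This is at most one, by Lemma \ref{TorusLem} and Proposition \ref{ComassProp}$(ii)$.

The plane $P$ meets only the first domain, where the map is injective on it, with Jacobian one. On $P'$ we have $k\alpha=\pi-\theta'\in[\frac\pi2,\pi)$. So $P'$ misses the first domain. Up to a null set it lies in the second, and also in the third unless $\theta'=\frac\pi2$. These two maps are injective on $P'$, with absolute Jacobians $\sin^2\theta'$ and $\cos^2\theta'$. We conclude from Lemma \ref{CountLem}, as in \eqref{Chain}.
\end{proof}

\section{Uniqueness of the Lagrangian catenoid}\label{UniqSec}

We use the monotonicity formula, the constancy theorem and Allard's regularity theorem for stationary varifolds, see \cite{Allard, Simon}.

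\begin{lemma}\label{LeafLem}
Let $V$ be a stationary integral $n$-varifold in an open set $W\subset\C^n$, with $\Lambda=1$ almost everywhere. Then $V$ is a sum, with positive integer multiplicities, of connected components of intersections of leaves with $W$.
\end{lemma}

\begin{proof}
By Proposition \ref{ComassProp}$(i)$, $V$ is supported in $X$, so almost all its tangent planes are tangent to $X$. On such planes $\Lambda=\max(|\Rea\Omega|,\beta|\Imm\Omega|)$. Hence they are tangent to the leaves.

In a small ball centred on $X\setminus\{0\}$ choose a branch of $w$. The function $\Imm w^n$ has zero gradient along $V$. So the restriction of $V$ to $\{\Imm w^n\in I\}$ is stationary for each open interval $I$. By monotonicity, any such restriction whose support meets the concentric ball of half the radius has mass bounded below. Thus $\Imm w^n$ takes finitely many values on the support of $V$ in the smaller ball. The claim follows from the constancy theorem.
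\end{proof}

\begin{lemma}\label{AnnLem}
For $n\geq3$ there are $\delta,c>0$ with the following property. If the graph of $u\colon\{r<|x|<R\}\subset\R^n\to\R^n$ is minimal and $|Du|\leq\delta$, then
\[
|x|\,|D^2u(x)|\leq c\Big(\frac{|x|}R+\frac r{|x|}\Big)^{1/2}\qquad\text{for }8r<|x|<\frac R8.
\]
\end{lemma}

\begin{proof}
We may take $R=1$. Each derivative $v=\partial_ju$ solves a system $\dv(A\,Dv)=0$ with $|A-I|\leq c\delta^2$. Interior estimates give $|Dv|\leq c/|x|$ for $2r<|x|<\frac12$.

Let $\tilde v=\chi v$, where $\chi$ is a standard cutoff vanishing on $B_{2r}$ and equal to one outside $B_{3r}$. For a test function $\phi$ on $B_{1/2}$, the equation for $v$ and Hardy's inequality give
\[
\Big|\int A\,D\tilde v\cdot D\phi\Big|\leq c\int_{B_{3r}}\Big(\frac{|D\phi|}r+\frac{|\phi|}{r^2}\Big)\leq cr^{\frac{n-2}2}\|D\phi\|_{L^2}.
\]
Put $I(\rho)=\int_{B_\rho}|D\tilde v|^2$, so $I(\frac12)\leq c$. Comparing $\tilde v$ with the harmonic function having the same values on $\partial B_\rho$, we find
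\[
I(t\rho)\leq c(t^n+\delta^4)I(\rho)+cr^{n-2},\qquad0<t<1,\quad\rho\leq\tfrac12.
\]
Choose $t$, and then $\delta$, so that $c(t^n+\delta^4)\leq t^{n-1}$. Iteration gives $I(\rho)\leq c(\rho^{n-1}+r^{n-2})$. The result follows from the interior estimate $|x|^2|Dv(x)|^2\leq c|x|^{2-n}I(2|x|)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{UniqThm}]
By Allard's theorem, outside a compact set $V$ consists of the graphs of two maps $u$ over exterior domains in $P_0$ and $P_1$, with $Du\to0$ at infinity. Lemma \ref{AnnLem}, with $R\to\infty$, gives $u=O(|x|^{1/2})$.

Suppose $u=\mathrm{const}+O(|x|^d)$ with $d<1$. The minimal surface system gives $\Delta u=O(|Du|^2|D^2u|)=O(|x|^{3d-4})$. So $u$ differs from a harmonic function by $O(|x|^{d'})$, for any $d'>3d-2$. A sublinear harmonic function on an exterior domain equals $\mathrm{const}+O(|x|^{2-n})$. After finitely many steps, $u$ has this form too. Since $P_0$ and $P_1$ are transverse, a translation removes both constants, and then
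\[
u=O(|x|^{2-n}),\qquad Du=O(|x|^{1-n}).
\]

Let $V_R$ be obtained from $V$ by deleting the two graphs over $\{|x|>R\}$. It lies in a ball of squared radius $R^2+O(R^{4-2n})$. By monotonicity,
\[
\M(V_R)\leq2\omega_nR^n+O(R^{2-n}).
\]
Cut off the maps $u$ over $\{R<|x|<2R\}$. The two resulting collars have total area $2\omega_n((2R)^n-R^n)+O(R^{2-n})$. Together with $V_R$ they form a competitor modulo $2$ for $(P_0\cup P_1)\cap B_{2R}$. Since $\Lambda\leq1$ on the collars, \eqref{Chain} gives
\[
\int_{V_R}\Lambda\geq2\omega_nR^n-O(R^{2-n}).
\]
Letting $R\to\infty$,  we get $\int_V(1-\Lambda)=0$. By Lemma \ref{LeafLem}, $V$ is a sum of leaves. The leaf $e^{\ii\pi l/n}L_c$ is asymptotic to $P_l\cup P_{l+1}$, with $P_n=P_0$. So the only possibilities are $P_0\cup P_1$ and $L_c$.
\end{proof}

\section{Nearly isoclinic pairs}\label{NearSec}

We first record a consequence of the monotonicity formula with boundary, in the form used by Gromov \cite{Gromov} and by Ekholm, White and Wienholtz \cite{EWW}.

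\begin{lemma}\label{DensLem}
Let $D_0,D_1$ be the closed unit discs of two transverse $n$-planes in $\R^{2n}$, $n\geq2$, and let $\Gamma=\partial D_0+\partial D_1$. Suppose that $T$ minimises mass modulo $p$ with boundary $\Gamma$, and that $\M(T)<2\omega_n$. Then $T$ has density $\Theta(z_0)<2$ at every $z_0\notin\Gamma$.
\end{lemma}

\begin{proof}
For $z_0=0$ this is monotonicity in the unit ball. Let $z_0\neq0$. Moving $T$ by the flow of a vector field $Z$, and adding the trace of $\Gamma$, gives a chain with boundary $\Gamma$. Hence
\[
\Big|\int_T\dv_TZ\Big|\leq\int_\Gamma|Z^\perp|,
\]
where $Z^\perp$ is the part normal to $\Gamma$. Take $Z=(z-z_0)/(|z-z_0|^n+t^n)$. Then $\dv_TZ\geq nt^n/(|z-z_0|^n+t^n)^2$, and letting $t\to0$ gives
\[
n\omega_n\Theta(z_0)\leq\sum_{l=0,1}\int_{\partial D_l}\frac{|(z-z_0)^\perp|}{|z-z_0|^n}.
\]
Each integral is the area of the radial projection of $\partial D_l$ from $z_0$. By Crofton's formula, it is $\frac12n\omega_n$ times the average number of intersections of $\partial D_l$ with an affine subspace of codimension $n-1$ through $z_0$. This number is almost always at most two. If $z_0\notin D_l$, it vanishes on a non-empty open set of subspaces. Since $D_0\cap D_1=\{0\}$, we obtain $\Theta(z_0)<2$.
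\end{proof}

\begin{proof}[Proof of Theorem \ref{MainThm}$(i)$]
Suppose $\sum_j\theta_j\geq\pi$ and $\theta_n-\theta_1<\varepsilon$. If $\theta_1\geq\frac\pi n$, part $(ii)$ applies. Otherwise all the angles are within $\varepsilon$ of $\frac\pi n$.

So, if the statement fails, there are pairs of planes converging to $P_0\cup P_1$, with angle sums at least $\pi$, whose unit spheres bound minimisers $T_i$ modulo $2$ with $\M(T_i)<2\omega_n$. We show that $T_i$ is an orientable manifold with boundary for large $i$. This contradicts Theorem \ref{LNThm}.

\emph{Step 1: the limit.} Let $D$ be the union of the unit discs of $P_0$ and $P_1$. A subsequence of $T_i$ converges to a compactly supported chain $T$ with $\partial T=\partial D$ and $\M(T)\leq2\omega_n$. By \eqref{Chain}, $T$ is minimising, $\Lambda=1$ almost everywhere on $T$, and $\M(T_i)\to\M(T)$. Apply Lemma \ref{LeafLem} in $\C^n\setminus\partial D$. The only bounded components of leaves there are the two punctured discs, so $T=D$. By Allard's interior and boundary regularity theorems \cite{Allard, AllardB}, the convergence is graphical and $C^1$ away from the origin, up to the boundary.

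\emph{Step 2: the scale of the neck.} Say that $T_i$ is \emph{$t$-graphical about $z_0$} in a spherical shell centred at $z_0$ if it consists there of two graphs, over $z_0+P_0$ and $z_0+P_1$, with $|u|\leq t|x|$ and $|Du|\leq t$. Fix a small $\delta$ as in Lemma \ref{AnnLem}. Let $r_i$ be the infimum of those $r$ for which $T_i$ is $\delta$-graphical about some $z_0\in B_{1/4}$ in $\{r<|z-z_0|<\frac12\}$.

By Step 1, $r_i\to0$. Moreover $r_i>0$. Otherwise $T_i$ would be $\delta$-graphical in a punctured ball. Each of the two graphs would then be stationary across the centre, giving density at least two there, against Lemma \ref{DensLem}.

Choose centres $z_i$ which work for $r=2r_i$. Then $z_i\to0$, because $D$ has density at most one away from the origin.

\emph{Step 3: the intermediate scales.} Integrating the estimate of Lemma \ref{AnnLem}, we see that the oscillation of $Du$ on $\{Kr_i\leq|x|\leq K^{-1}\}$ is at most $cK^{-1/2}$, for large $K$ and both graphs. At $|x|=K^{-1}$ we have $Du\to0$ as $i\to\infty$, by Step 1. At $|x|=Kr_i$ we have $|u|\leq\delta Kr_i$. It follows that for each $t>0$ there is $K_t$ such that, for large $i$,
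\begin{equation}\label{Neck}
T_i\text{ is $t$-graphical about $z_i$ in }\{K_tr_i<|z-z_i|<\tfrac34\}.
\end{equation}

\emph{Step 4: the neck.} By monotonicity and compactness, a subsequence of $r_i^{-1}(T_i-z_i)$ converges, both as chains and as varifolds, to an area-minimising cycle modulo $2$ in $\C^n$. By \eqref{Neck}, this limit satisfies the assumptions of Theorem \ref{UniqThm}.

Suppose it equals $z_*+(P_0\cup P_1)$. Then the convergence is smooth away from $z_*$. Together with \eqref{Neck}, this shows that for large $i$ the chain $T_i$ is $\delta$-graphical about $z_i+r_iz_*$, in the shell with radii $\frac12r_i$ and $\frac12$. This contradicts the definition of $r_i$.

So the limit is a translate of some $L_c$, and the convergence is smooth on compact sets by Allard's theorem. By \eqref{Neck} and Step 1, $T_i$ is obtained from a piece diffeomorphic to $S^{n-1}\times[0,1]$ by attaching a graphical annulus to each end. Hence it is orientable, which completes the proof.
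\end{proof}

\section{Higher moduli}\label{ModpSec}

\begin{proof}[Proof of Theorem \ref{ModpThm}]
If \eqref{OrCrit} fails, reduce Lawlor's competitor modulo $p$. Suppose that \eqref{OrCrit} holds. By Lemma \ref{MonoLem}$(i)$ we may discard the vanishing angles, so the planes are transverse and $n\geq2$. Suppose that there is a minimiser $T$ as in Lemma \ref{DensLem}, with $\M(T)<2\omega_n$.

We use the standard stratification of minimisers modulo $p$, see \cite{White}: outside a set of Hausdorff dimension at most $n-2$, every point of $\operatorname{spt}T\setminus\Gamma$ has a tangent cone which is a stationary cycle modulo $p$, invariant along an $(n-1)$-plane.

Such a cone is a union of half-planes, with total multiplicity $2\Theta\leq3$ by Lemma \ref{DensLem}. The signed multiplicities add up to zero modulo $p$, and hence to zero, since $p\geq4$. So the total multiplicity is two, and the cone is a plane of multiplicity one. By Allard's theorem the point is regular.

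Thus, off $\Gamma$ and a relatively closed set of zero $(n-1)$-dimensional measure, $T$ is a smooth submanifold with locally constant multiplicity $\pm1\in\Z/p$. This determines an orientation, and so an integer rectifiable current $\tilde T$ of the same mass.

A flat $(n-1)$-chain supported on a set of zero $(n-1)$-dimensional measure vanishes, and a flat cycle supported on a connected oriented closed $(n-1)$-manifold is a multiple of it (\cite{Federer}, 4.1.20 and 4.1.31). Hence
\[
\partial\tilde T=m_0\,\partial D_0+m_1\,\partial D_1,\qquad m_0\equiv m_1\equiv1\pmod p.
\]
Since $m_0+m_1\equiv2$ modulo $p$ and $p\geq4$, we have $|m_0+m_1|\geq2$. Integrating the calibration of Theorem \ref{LNThm} over $\tilde T$ gives $\M(T)\geq|m_0+m_1|\,\omega_n\geq2\omega_n$, a contradiction.
\end{proof}

\end{document}
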